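\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\textsf{OPT}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{A Polynomial-Time Approximation Scheme for\\ Optimal Auctions with Many Unit-Demand Buyers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a polynomial-time approximation scheme for revenue maximization with any number of unit-demand buyers and any number of items, when the values are independent and have arbitrary discrete distributions. For every fixed $\eps>0$, a randomized polynomial-time algorithm finds an auction that is exactly Bayesian incentive compatible, is ex-post individually rational, and earns a $1-\eps$ fraction of the revenue of the optimal randomized auction. Earlier polynomial-time algorithms lose a constant factor, and even the existence of a subexponential-time scheme was open.
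\end{abstract}

\section{Introduction}

A seller owns $m$ different items and faces $n$ \emph{unit-demand} buyers, each of whom has use for only one item. The value $v_{ij}$ of buyer $i$ for item $j$ is private. The seller knows that the $nm$ values are independent, and is given their distributions as lists of values and probabilities. The task is to find a truthful auction with the largest expected revenue. Myerson~\cite{Mye81} solved the case of one item. Chawla, Hartline and Kleinberg~\cite{CHK07} began the algorithmic study of one buyer with many items, and Chawla, Hartline, Malec and Sivan~\cite{CHMS10} that of the full market.

Exact optimization is hard already for one buyer. Chen, Diakonikolas, Paparas, Sun and Yannakakis~\cite{CDP14} proved that optimal item pricing is NP-hard. They asked about approximation schemes and about randomized mechanisms, and optimal randomized mechanisms were later shown to be intractable as well~\cite{CDO15}. These results leave open how much revenue an efficient algorithm has to give up. With many buyers, the known algorithms either lose a constant factor or take time polynomial in the number of value vectors of a buyer, which is exponential in $m$. Kothari, Mohan, Schvartzman, Singla and Weinberg~\cite[Open Question~2]{KMS19} asked whether there is an approximation scheme for multiple buyers that runs even in subexponential time.

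\medskip
\noindent{\bf Our Results.}
\emph{We show that the problem has a polynomial-time approximation scheme} (Theorem~\ref{theo:main}). This answers the question of~\cite{KMS19} for unit-demand buyers. Both $n$ and $m$ are part of the input, and the distributions need not be identical, regular, or of bounded range. The guarantee is multiplicative, it holds against all randomized Bayesian incentive compatible auctions, and the auction we compute satisfies the incentive constraints exactly. The proof also shows that a near-optimal auction needs only logarithmically many bits from each buyer (Theorem~\ref{theo:menu}). The exponent of the running time is a tower of height $O(1/\eps^2)$, so the algorithm is not a practical one.

Two difficulties have to be handled together. A buyer has exponentially many types, and the part of her type that matters depends on which items the auction gives to the other buyers. Suppose that we have a guess $y_{ij}$ for the probability that buyer $i$ receives item $j$. Call $v_{ij}$ \emph{high} if it lies in the top $Ky_{ij}$ or so of its distribution, for a large constant $K$. A buyer has at most $K$ high values in expectation, so a linear program that sees only the high values can be kept to polynomial size. Our program accounts for everything else by crediting the seller with a fixed amount for each unit of allocation. We prove two facts about it.
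\begin{itemize}
\item Whatever the guess, the program nearly bounds the revenue of \emph{every} auction from above. This is not automatic, because the program in effect raises all low values to a common threshold, which creates new profitable deviations. We use independence to show that real buyers already have almost all of these deviations.
\item A solution whose allocation probabilities agree with the guess can be turned into an auction of nearly the same value. The credited amounts are collected by selling lotteries that are spread thinly over many items. To fit these lotteries into the matching, we show that the allocation of high values can be decided locally.
\end{itemize}
Thus every guess yields either a near-optimal auction or a hyperplane that separates it from the good guesses, and the ellipsoid method finishes the search.

\medskip
\noindent{\bf Previous Work.}
For many unit-demand buyers, sequential posted prices give a constant-factor approximation~\cite{CHMS10,CMS15}; the duality analysis of Cai, Devanur and Weinberg~\cite{CDW16} gives the factor $24$. Cai, Oikonomou and Zhao~\cite{COZ22} compute constant-factor approximations for richer valuations. Cai, Daskalakis and Weinberg~\cite{CDW12} compute near-optimal auctions in time polynomial in the total number of types. Approximation schemes for several buyers are also known under symmetry or hazard-rate assumptions~\cite{DW12,CH13}. For a single buyer, Bowers, Garbea, Pountourakis and Taggart~\cite{BGPT25} give a PTAS for item pricing, improving on~\cite{CD11}. The result closest to ours is the quasi-polynomial time scheme of~\cite{KMS19} for the optimal randomized mechanism, also for a single buyer.

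\medskip
\noindent{\bf Related Work.}
Several of our tools have been used before. Thresholds tied to ex-ante allocation probabilities are common in constant-factor analyses~\cite{CHMS10,COZ22}. Running the ellipsoid method with a rounding procedure as its oracle is the round-or-cut method~\cite{CFLP00}. Work on stochastic matching~\cite{BDH20,BD20} splits edges into two classes with a gap between them, and matches the first class by a local algorithm so that the second can be added afterwards; see also~\cite{BBD22,ACR26}. Section~\ref{sec:round} follows this plan, but must preserve the allocation of every type separately. Section~\ref{sec:exact} adapts the method of restoring incentives by assigning types to discounted options~\cite{HKM11,BH11,DW12,RW15,COVZ21}, and follows~\cite{DHKN17} in using Bernoulli factories to remove sampling error.

\medskip
Section~\ref{sec:prelim} states the results and collects basic facts. Section~\ref{sec:exact} shows that small expected violations of the incentive constraints can be removed. Section~\ref{sec:relax} defines the linear program and proves the upper bound, and Section~\ref{sec:round} rounds its solutions. Section~\ref{sec:alg} gives the algorithm, and Section~\ref{sec:conc} lists open problems.

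\section{Preliminaries}\label{sec:prelim}

\subsection{Problem Definition and Main Results}

A \emph{pair} $e=(i,j)\in[n]\times[m]$ consists of a buyer and an item. The values $v_e\ge0$ are independent and have finite supports. An instance $I$ lists all values and probabilities as rational numbers, and $|I|$ is its length in bits. We write $v_i=(v_{i1},\ldots,v_{im})$.

An \emph{auction} receives from each buyer a vector in the support of her distribution. It outputs a random matching of buyers to items, together with payments. (Assigning several items to a buyer does not help, since one can keep only her reported favorite.) Suppose that buyer $i$ reports $v$ and the others report truthfully. Let $x_i(v)\in[0,1]^m$ list her probabilities of receiving the items, and let $p_i(v)$ be her expected payment. The auction is \emph{Bayesian incentive compatible} (BIC) and \emph{individually rational} (IR) if
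$$v\cdot x_i(v)-p_i(v)\ge v\cdot x_i(v')-p_i(v')\qquad\text{and}\qquad v\cdot x_i(v)-p_i(v)\ge0$$
for all $i,v,v'$. It is \emph{ex-post IR} if a truthful buyer never pays more than her value for what she receives. Let $\opt$ be the maximum of $\sum_i\Ex[p_i(v_i)]$ over all BIC and IR auctions.

\begin{theo}\label{theo:main}
There are a function $c$ and a randomized algorithm that, given $I$ and $\eps>0$, runs in time $|I|^{c(\eps)}$ and has the following guarantee. With probability at least $1-2^{-|I|}$, it outputs a BIC and ex-post IR auction that has revenue at least $(1-\eps)\opt$ and runs in expected time $|I|^{c(\eps)}$ on every profile of reports.
\end{theo}

\begin{theo}\label{theo:menu}
Revenue $(1-\eps)\opt$ is also achieved by a BIC and IR auction in which each buyer is shown a random menu of at most $|I|^{c(\eps)}$ priced lotteries and reports only her choice. Apart from a fixed lottery that she receives for free, each of these lotteries involves at most $c(\eps)$ items.
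\end{theo}

We assume that $1/\eps$ is an integer larger than a suitable absolute constant, and prove both theorems with $1-80\eps$ in place of $1-\eps$. ``Polynomial'' means polynomial in $|I|$ for fixed $\eps$. The algorithm estimates polynomially many probabilities by sampling, each to inverse polynomial accuracy. By Hoeffding's inequality, all estimates are accurate with the required probability, and we assume below that they are. Buyers whose values are all identically zero are deleted.

\subsection{Revenue Bounds}

For $q,y\in(0,1]$ let
$$V_e(q)=\max\{t:\Pr[v_e\ge t]\ge q\}\qquad\text{and}\qquad R_e(y)=\max_{0<q\le y}qV_e(q).$$
The function $V_e$ is nonincreasing, and $V_e(q)$ is distributed as $v_e$ when the \emph{quantile} $q$ is uniform. Since $V_e(q)\le V_e(q/K)$ for $K\ge1$, we have
\begin{equation}\label{eq:scale}
qV_e(q)\le KR_e(y)\qquad\text{whenever } 0<q\le\min(1,Ky).
\end{equation}
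Let $R^*=\max_eR_e(1)$, so that $\Pr[v_e\ge t]\le R^*/t$ for all $e$ and $t>0$. A single posted price earns $R^*$, and each support point contributes at most $R^*$ to $\Ex[v_e]$. Hence $R^*\le\opt\le|I|R^*$.

Let $\calP$ be the polytope of \emph{fractional matchings}, the nonnegative $n\times m$ matrices whose row and column sums are at most $1$. The \emph{ex-ante allocation} of an auction is the matrix $(\Ex[x_{ij}(v_i)])\in\calP$. For $y\in\calP$ with positive entries, let $B(y)=\sum_eR_e(y_e)$. The next lemma is a standard posted-price bound (cf.~\cite{CHMS10}).

\begin{lemma}\label{lem:bench}
$B(y)\le8\,\emph{\opt}$.
\end{lemma}
\begin{proof}
Choose $q_e\le y_e$ attaining $R_e(y_e)$. Offer each pair $e$ at price $V_e(q_e)$, independently with probability $q_e/(4\Pr[v_e\ge V_e(q_e)])$. The buyers arrive in order, and each takes a favorite unsold item offered to her if its utility is nonnegative. Call $e$ active if it is offered and $v_e\ge V_e(q_e)$. Pairs are active independently, with probabilities $q_e/4$. A pair is sold if it is active and no other pair with the same buyer or item is. This has probability at least $(q_e/4)(1-1/4-1/4)=q_e/8$.
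\end{proof}

\subsection{Feasible Interim Rules}

Suppose that the buyers send independent \emph{messages} $\sigma_i$, where $\sigma_i$ has distribution $f_i$ with finite support $\Sigma_i$. An \emph{allocation procedure} maps each profile of messages to a random matching. Its \emph{interim rule} lists the probabilities $x_{ij}(\sigma)$ that $i$ receives $j$ given that $\sigma_i=\sigma$. We call such rules \emph{feasible}, and denote the set of them by $\calF$.

The set $\calF$ is convex. It is closed under decreasing coordinates toward $0$, because items can be withheld at random. In proving that a rule is feasible, we may use a procedure that outputs points of $\calP$, since these are mixtures of matchings. The procedure may also use further data about each buyer, provided that the pairs (message, data) are independent across buyers, since it can sample the data given the message.

We need two facts about $\calF$. The first is a simple case of Alaei's rounding~\cite{Ala11}.

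\begin{lemma}\label{lem:half}
Let $x\ge0$ and $\eta>0$ satisfy $\sum_jx_{ij}(\sigma)\le\eta$ for all $i,\sigma$, and $\sum_i\Ex[x_{ij}(\sigma_i)]\le\eta$ for all $j$. Then $x/(2\eta)$ is feasible.
\end{lemma}
\begin{proof}
Assume $\eta=1$, and let $F_{ij}=1-\frac12\sum_{k<i}\Ex[x_{kj}(\sigma_k)]\ge\frac12$. The buyers arrive in order. Buyer $i$ requests at most one item, choosing $j$ with probability $x_{ij}(\sigma_i)$. If the item is still free, she gets it with probability $1/(2F_{ij})$. By induction, it is free with probability $F_{ij}$, independently of her message and request.
\end{proof}

The second fact is an approximate separation oracle. Oracles of this kind are due to~\cite{CDW12}. We include a short proof by Blackwell's approachability argument~\cite{Bla56}.

\begin{lemma}\label{lem:oracle}
Let $d=m\sum_i|\Sigma_i|$. Given the $f_i$, a rational $x\in[0,1]^d$ and $\xi\in(0,1)$, one can find one of the following in randomized time polynomial in the input length and $1/\xi$:
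\begin{enumerate}
\item a polynomial-time allocation procedure whose interim rule is within $\xi$ of $x$ in every coordinate;
\item an inequality that holds on $\calF$ and fails at $x$, with integer coefficients bounded by $\mathrm{poly}(d/\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J=\lceil20d/\xi^2\rceil$, let $\bar x$ be $x$ rounded down to multiples of $1/J$, and start with $\psi=0\in\mathbb{R}^d$. In round $k=1,\ldots,J$, consider the procedure that picks a maximum-weight matching for the weights $\psi_{ij}(\sigma_i)/f_i(\sigma_i)$. Its interim rule $x^k$ maximizes $\langle\psi,\cdot\rangle$ over $\calF$. By sampling the other buyers' messages for each $i$ and $\sigma$, compute $\hat x^k\in\{0,1/J,\ldots,1\}^d$ within $1/J$ of $x^k$. Every $z\in\calF$ satisfies
$$\langle\psi,z\rangle\le\langle\psi,\hat x^k\rangle+\|\psi\|_1/J.$$
If $x$ violates this inequality, return it, multiplied by $J^2$. Otherwise add $\bar x-\hat x^k$ to $\psi$. As $\langle\psi,\bar x-\hat x^k\rangle\le2\|\psi\|_1/J\le2d$, this increases $\|\psi\|_2^2$ by at most $5d$. If all rounds are completed, the average of the $x^k$ is within $\sqrt{5d/J}+2/J\le\xi$ of $x$, and we return the uniform mixture of the $J$ procedures.
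\end{proof}

\section{Exact incentive compatibility}\label{sec:exact}

In this section we show that it is enough to construct a polynomial-size table of options in which the expected gain from lying is small.

\begin{definition}
A \emph{draft} assigns to each buyer $i$ a random message $\sigma_i\in\Sigma_i$, such that the pairs $(v_i,\sigma_i)$ are independent across buyers. It specifies a feasible interim rule $x$ and prices $P_i(\sigma)\in\mathbb{R}$. The \emph{regret} of buyer $i$ is
$$\reg_i=\max\Big\{0,\ \max_{\sigma\in\Sigma_i}\big(v_i\cdot x_i(\sigma)-P_i(\sigma)\big)\Big\}-\big(v_i\cdot x_i(\sigma_i)-P_i(\sigma_i)\big).$$
The \emph{score} of the draft is $\sum_i\Ex[P_i(\sigma_i)-\reg_i/\eps]$.
\end{definition}

\begin{lemma}\label{lem:exact}
Suppose we are given the tables $f_i,x_i,P_i$ of a draft with score $\Gamma$, and that they have polynomial size. In randomized polynomial time we can construct a BIC and ex-post IR auction that runs in expected polynomial time and has revenue at least $(1-\eps)^2(\Gamma-\eps R^*)$.
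\end{lemma}

The proof uses Huber's linear Bernoulli factory~\cite{Hub16}. Given $C>1$, $\eta>0$, and a coin of unknown bias $q$ with $Cq\le1-\eta$, it flips a coin of bias exactly $Cq$, using at most $9.5\,C/\eta$ flips in expectation.

\begin{proof}
Let $\xi=\eps/(8n^2m)$. We first add surcharges so that no message is chosen much more often than the draft intends. We then allocate the items, and finally correct the error in the interim rule.

\medskip\noindent{\bf Surcharges.}
Fix a buyer and omit her index. We may assume $P\ge0$: if the smallest price is negative, raising all prices by its absolute value leaves the regret unchanged. For $\lambda\in\mathbb{R}_+^\Sigma$, consider the menu that offers each $x(\sigma)$ at price $(1-\eps)P(\sigma)+\lambda(\sigma)$, along with an empty option $\nil$ at price $0$. Let $g_\lambda(\sigma)$ be the probability that the buyer chooses $\sigma\in\Sigma$, under a fixed tie-breaking rule.

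Call $\eps P(\sigma)-\lambda(\sigma)$ the discount of $\sigma$, and give $\nil$ discount $0$. The buyer weakly prefers her choice to her draft message. So the discount of her choice is at least the discount of her draft message minus her regret. Taking expectations and dividing by $\eps$ gives
\begin{equation}\label{eq:discount}
\langle g_\lambda,P\rangle\ge\langle f,P\rangle-\Ex[\reg]/\eps-\langle\lambda,f-g_\lambda\rangle/\eps.
\end{equation}
Her expected payment is at least $(1-\eps)\langle g_\lambda,P\rangle$.

Let $\mu=\eps^2R^*/(2n)$ and $\lambda^1=0$. For $k=1,\ldots,J$, with $J$ chosen below, compute empirical frequencies $\hat g^k$ with $\|\hat g^k-g_{\lambda^k}\|_1\le1/J$, and set
$$\lambda^{k+1}=\big(\lambda^k+\mu(\hat g^k-f)\big)^+.$$
The buyer will face the menu $\lambda^k$ for a uniformly random $k\in[J]$, drawn independently for each buyer.

Summing $\|\lambda^{k+1}\|_2^2\le\|\lambda^k\|_2^2-2\mu\langle\lambda^k,f-\hat g^k\rangle+2\mu^2$ shows that the average of $\langle\lambda^k,f-\hat g^k\rangle$ is at most $\mu$. Since $\|\lambda^k\|_\infty\le\mu J$, the average of $\langle\lambda^k,f-g_{\lambda^k}\rangle$ is at most $2\mu$. By (\ref{eq:discount}), the prices of the options chosen by all buyers sum to at least $(1-\eps)(\Gamma-\eps R^*)$ in expectation.

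If $\lambda^k(\sigma)\ge\mu\sqrt J$, then only a buyer with some value at least $\mu\sqrt J$ chooses $\sigma$, so $g_{\lambda^k}(\sigma)\le mR^*/(\mu\sqrt J)$. Counting from the last round in which $\lambda^k(\sigma)<\mu\sqrt J$, we get
$$\sum_{k=1}^J\big(\hat g^k(\sigma)-f(\sigma)\big)\le\frac{\lambda^{J+1}(\sigma)}{\mu}\le\sqrt J+1+J\left(\frac{mR^*}{\mu\sqrt J}+\frac1J\right)\le\frac{5nm\sqrt J}{\eps^2}.$$
Let $g$ and $\hat g$ be the averages of the $g_{\lambda^k}$ and of the $\hat g^k$. For a large enough polynomial $J$, we have $\|g-\hat g\|_1\le\xi$ and $\|(\hat g-f)^+\|_1\le\xi$.

\medskip\noindent{\bf Allocation.}
Since $x$ is feasible, Lemma~\ref{lem:oracle} returns a procedure whose interim rule is within $\xi$ of $x$. Run it on the chosen messages. For a buyer who chose $\nil$, submit a dummy message and withhold whatever it wins. The dummy is drawn in proportion to $(f-\hat g)^+$, or arbitrarily if this vector is zero. The probability of $\nil$ is within $2\xi$ of $\|(f-\hat g)^+\|_1$, so the distribution of the submitted message is within $4\xi$ of $f$ in $\ell_1$. Hence the probability $x'_{ij}(\sigma)$ that buyer $i$ receives $j$ after choosing $\sigma$ satisfies $|x'_{ij}(\sigma)-x_{ij}(\sigma)|\le2n\xi$. Put $x_{ij}(\nil)=x'_{ij}(\nil)=0$.

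\medskip\noindent{\bf Correction.}
The auction makes each buyer's choice according to her report. With probability $1-\eps$ it allocates as above. Otherwise it picks one pair $(i,j)$ uniformly at random, and gives $j$ to $i$ with probability
$$t=\tfrac12+C\big(x_{ij}(\sigma)-x'_{ij}(\sigma)\big)\in\big[\tfrac14,\tfrac34\big],\qquad C=(1-\eps)nm/\eps,$$
where $\sigma$ is her choice. In total she receives $j$ with probability exactly $(1-\eps)x_{ij}(\sigma)+\eps/(2nm)$.

A coin of bias $t$ is obtained as follows. We can flip a coin of bias $x'_{ij}(\sigma)$ by simulating the other buyers. By complementing $t$, $x_{ij}(\sigma)$ and $x'_{ij}(\sigma)$ if necessary, we may assume $x_{ij}(\sigma)\le1/2$. An even mixture of this coin with one of known bias $1-x_{ij}(\sigma)-1/(2C)$ has bias $(1-t/C)/2$. We double this bias with Huber's factory, complement the result, and multiply its bias by $C$. The two margins are at least $1/(4C)$ and $1/4$, so the expected time is polynomial.

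Charge each buyer $1-\eps$ times the price of her choice. Her expected utility is then $1-\eps$ times her utility in the menu, plus a nonnegative term that does not depend on her choice. So the auction is BIC and IR, and has the stated revenue. Given her menu and report, the charge is a known fraction, between $0$ and $1$, of her expected reported value for the allocation. Charging instead that fraction of her reported value for the item she actually receives preserves all expected payments and makes the auction ex-post IR.
\end{proof}

\section{A relaxation of polynomial size}\label{sec:relax}

In this section and the next we fix a \emph{guess} $y\in\calP$ with positive rational entries. All the definitions below depend on it. Let $b_i=\sum_jR_{ij}(y_{ij})>0$, so that $\sum_ib_i=B(y)$.

\subsection{Thresholds and Signals}

For $k\ge2$, let $\theta_e[k]=V_e(ky_e/2)$ if $ky_e\le1$, and $\theta_e[k]=0$ otherwise. This is nonincreasing in $k$ and at most $V_e(y_e)$, so $\theta[k]\cdot y\le B(y)$. Let $K_0=1/\eps$ and $K_{t+1}=2^{2^{K_t}}$. By telescoping, some $t<1/\eps^2$ satisfies $(\theta[K_t]-\theta[K_{t+1}])\cdot y\le\eps^2B(y)$. Fix the first such $t$, and put
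$$K=K_t,\quad K'=K_{t+1},\quad\theta=\theta[K],\quad\Delta=\theta[K]-\theta[K'],\quad N=K^{10},\quad\delta=\eps/N.$$
Thus
\begin{equation}\label{eq:gap}
\theta_i\cdot y_i\le b_i\ \text{ for all } i,\qquad\text{and}\qquad\Delta\cdot y\le\eps^2B(y).
\end{equation}
We call a quantity \emph{negligible} if it is at most $2^{K^{O(1)}}/\sqrt{K'}$, with an absolute constant in the exponent. Since $K\ge1/\eps$ is large, the finitely many negligible quantities that occur below are all smaller than both $\eps^3$ and $\delta$.

Let $Q_e=Ky_e/2$ if $Ky_e\le1$, and $Q_e=1$ otherwise. Then $Q_e\le Ky_e$, and either $Q_e\le1/2$ or $Q_e=1$. Call $e$ \emph{light} if $K'y_e\le1$. Let $\pi_e=K'y_e/4$ if $e$ is light, and $\pi_e=0$ otherwise.

We generate $v_e$ as follows. The pair $e$ is \emph{high} with probability $Q_e$, and independently it is \emph{spare} with probability $\pi_e$. Three values $v^H_e,v^A_e,v^L_e$ are obtained by applying $V_e$ to independent uniform quantiles from the intervals
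$$(0,\,Q_e],\qquad(Q_e,\,Q_e+(1-Q_e)\pi_e],\qquad(Q_e+(1-Q_e)\pi_e,\,1],$$
where an empty interval gives the value $0$. The \emph{low value} of $e$ is $v^A_e$ if $e$ is spare, and $v^L_e$ otherwise. Finally, $v_e$ is $v^H_e$ if $e$ is high, and is the low value otherwise. This gives $v_e$ its correct distribution. Since $Q_e+\pi_e\le K'y_e/2$ for light pairs, we have
\begin{equation}\label{eq:order}
v^H_e\ge\theta_e\ge v^A_e,v^L_e;\qquad v^A_e\ge\max(v^L_e,\ \theta_e-\Delta_e)\ \text{ if $e$ is light};\qquad\theta_e=\Delta_e\ \text{ if not.}
\end{equation}

The \emph{state} $\omega_e$ records whether $e$ is high and, if so, the quantile of $v^H_e$. Write $\omega_i=(\omega_{ij})_j$, and let $S_i$ and $A_i$ be the sets of high and of spare items of buyer $i$. She is \emph{regular} if $|S_i|\le N$ and all her high values are at most $Nb_i$. Her \emph{kept set} $\kappa_i$ is $S_i$ if she is regular. Otherwise it consists only of her most valuable high item, with ties broken by index. Let $D_i$ be her largest value on $S_i\setminus\kappa_i$, or $0$ if this set is empty.

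\begin{lemma}\label{lem:drop}
Buyer $i$ is irregular with probability at most $2K^{-9}$, and $\Ex[D_i]\le\eps^3b_i$.
\end{lemma}
\begin{proof}
We have $\Ex|S_i|\le K$. By (\ref{eq:scale}), her expected number of high values that are at least $t$ is at most $Kb_i/t$. Markov's inequality gives the first claim. If $D_i\ge t>0$, she is irregular and has two high values that are at least $t$. By independence,
$$\Ex[D_i]\le\int_0^\infty\min\Big\{2K^{-9},\ \tfrac12(Kb_i/t)^2\Big\}\,dt=2K^{-7/2}b_i\le\eps^3b_i.\qedhere$$
\end{proof}

The \emph{signal} $s_i$ of buyer $i$ says whether she is regular, and lists her kept items with their values. It is a function of $\omega_i$. It determines her \emph{excess vector} $h_i(s_i)\ge0$, which equals $v_{ij}-\theta_{ij}$ on kept items and $0$ elsewhere.

There are polynomially many signals, and their probabilities can be computed exactly. For a regular signal the probability is a product over the items. For an irregular signal with item $j$ and value $t$, we compute the probability that $j$ is the most valuable high item and has value $t$, which is also a product, and subtract the regular signals contained in this event. Signals of probability zero are discarded.

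\subsection{The Linear Program}

The program $\mathrm{LP}(y)$ has variables $a_i(s)\in\mathbb{R}_+^m$ and $p_i(s),u_i(s)\in\mathbb{R}$ for each buyer $i$ and signal $s$, and a further variable $y'\in\calP$. The constraints are as follows, where $\calF$ is defined with the signals as messages:
\begin{align}
&a\in\calF,\label{lp:F}\\
&\textstyle\sum_ja_{ij}(s)\le1,\qquad a_{ij}(s)=0\ \text{ if $j$ is not kept in $s$},\qquad\Ex[a_{ij}(s_i)]\le y'_{ij},\label{lp:a}\\
&u_i(s)\ge0,\qquad u_i(s)\ge h_i(s)\cdot a_i(s')-p_i(s')\quad\text{for all $i,s,s'$}.\label{lp:u}
\end{align}
With $r_i(s)=u_i(s)-h_i(s)\cdot a_i(s)+p_i(s)$, the objective is
$$\Phi=\sum_i\Ex\big[p_i(s_i)-r_i(s_i)/\eps\big]+\big((1+\eps)\theta+\Delta/\eps\big)\cdot y'.$$
The first term is the score of an auction for the excess values. The second credits the seller with roughly $\theta_e$ for each unit of $y'_e$. The guess $y$ determines the coefficients of the program, while $y'$ is free to differ from it.

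\begin{lemma}\label{lem:upper}
Consider any BIC and IR auction, with ex-ante allocation $y'$ and revenue $\Gamma$. Then $\mathrm{LP}(y)$ has a solution with this $y'$ and with $\Phi\ge\Gamma-2\eps B(y)$.
\end{lemma}

The rest of the section proves this lemma. We fix the auction and a buyer, and omit her index. Let $x^*,p^*$ be her interim allocation and payment. For $w\in\mathbb{R}_+^m$ let
$$u^*(w)=\max\Big\{0,\ \max_v\big(w\cdot x^*(v)-p^*(v)\big)\Big\},$$
where $v$ ranges over her support. This function is nondecreasing and $1$-Lipschitz in $\ell_\infty$. For $v$ in the support, BIC and IR give $u^*(v)=v\cdot x^*(v)-p^*(v)$, and therefore
\begin{equation}\label{eq:subgrad}
u^*(w)\ge u^*(v)+(w-v)\cdot x^*(v)\qquad\text{for all } w.
\end{equation}

\subsection{Adding Spare Items}

Constraint (\ref{lp:u}) treats a deviating buyer as if she valued each low item at its threshold. A real buyer comes close to this on her spare items. She has far more spare items than high ones, and we show that a few additional spare items are worth little to her on average.

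An \emph{assignment} $c$ on a set $C$ of items gives each $j\in C$ a quantile $c_j\in(0,Q_j]$. For example, the state $\omega$ is an assignment on $S$. For a set $T$ of light items disjoint from $C$, let $v(c,T)$ be the random vector that equals $V_j(c_j)$ on $C$, equals $v^A_j$ on $T$, and takes the low values elsewhere. Define
$$U(c,T)=\Ex[u^*(v(c,T))],\qquad U(c)=U(c,\emptyset),\qquad g(c,T)=U(c,T)-U(c).$$
By (\ref{eq:order}), extending $c$ to more items outside $T$ cannot decrease $U(c,T)$, and $0\le g(c,T)\le\max_{j\in T}\theta_j$, where an empty maximum is $0$. Let $\bar g(C,T)$ be the average of $g(c,T)$ over a uniformly random assignment $c$ on $C$.

Call $(C,T)$ \emph{admissible} if $C$ contains every item with $Q_j=1$, and $T$ is a set of light items disjoint from $C$. Let
$$G(\omega)=\sum_Tg(\omega|_{S\setminus T},T),$$
where $T$ ranges over all sets of light items in $S$. Then $\Ex[G]=\sum\Pr[S=C\cup T]\,\bar g(C,T)$, summed over admissible $(C,T)$.

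\begin{lemma}\label{lem:plant}
Let $\rho=4K/K'$. Then $\Ex[G]\le\sqrt\rho\,\big(\theta\cdot y'+Ke^{3K}b\big)$.
\end{lemma}
\begin{proof}
Let $(C,T)$ be admissible. Every light item has $Q_j/(1-Q_j)\le Ky_j=\rho\pi_j$, so
$$\Pr[S=C\cup T]\le\rho^{|T|}\Pr[S=C,\ T\subseteq A].$$
The event on the right has positive probability. Conditioned on it, $v$ is distributed as $v(c,T)$ for a uniformly random $c$. Applying (\ref{eq:subgrad}) at the point $v(c,T)$ with $w=v(c,\emptyset)$ gives
$$\bar g(C,T)\le\sum_{j\in T}\theta_j\,\Ex\big[x^*_j(v)\mid S=C,\ T\subseteq A\big].$$
Let $W_j=\one[j\in A](1+\rho)^{|A|-1}$. Multiplying the two bounds and summing, we get
$$\Ex[G]\le\sum_j\theta_j\,\Ex\Big[x^*_j(v)\sum_{T:\,j\in T\subseteq A}\rho^{|T|}\Big]=\rho\sum_j\theta_j\,\Ex[x^*_j(v)W_j].$$
By independence, $\Ex[W_j^2]\le\pi_j\prod_k(1+3\rho\pi_k)\le\pi_je^{3K}$. Also $x^*_jW_j\le x^*_j/\sqrt\rho+\sqrt\rho\,W_j^2$, as one sees by comparing $W_j$ with $1/\sqrt\rho$. The lemma follows from $\Ex[x^*_j]=y'_j$, $\rho\pi_j\le Ky_j$ and (\ref{eq:gap}).
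\end{proof}

The next lemma turns this average bound into one that holds for every deviation. The error is split between the buyer who deviates and the state that she imitates.

\begin{lemma}\label{lem:split}
There are functions $\alpha,\beta\ge0$ of the state, with $\Ex[\alpha+\beta]\le3\eps^3b+\eps^3\theta\cdot y'$, for which the following holds. Let $\omega$ be a state with high set $S$, and let $\omega'$ be a state with kept set $\kappa'$. Let $c$ be the restriction of $\omega$ to $C=\kappa'\cap S$, and let $T$ be the set of light items in $\kappa'\setminus S$. Then
$$g(c,T)\le\alpha(\omega)+\beta(\omega').$$
\end{lemma}
\begin{proof}
Let $L=K^{30}$, and divide each interval $(0,Q_j]$ into $L$ cells of equal length. Let $\osc_j(q)$ be the difference between the largest and smallest values of $V_j$ on the cell containing $q$. Writing $S'$ for the high set of $\omega'$, define
$$\alpha(\omega)=\sum_{j\in S}\min\{Nb,\ 2\,\osc_j(\omega_j)\},\qquad
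\beta(\omega')=D(\omega')+G(\omega')+L^N\sum\bar g(C_1,T_1),$$
where the last sum is over admissible $(C_1,T_1)$ with $C_1\cup T_1\subseteq S'$. We may assume $T\ne\emptyset$, and consider two cases.
\begin{itemize}
\item {\bf Case 1:} $\omega'$ is irregular. Then $T=\kappa'$ is a single item and $c$ is empty. Let $c'=\omega'|_{S'\setminus T}$. We have $U(c,T)\le U(c',T)$ by monotonicity, and $U(c)\ge U(c')-D(\omega')$ by the Lipschitz property. Hence $g(c,T)\le g(c',T)+D(\omega')\le\beta(\omega')$.
\item {\bf Case 2:} $\omega'$ is regular. Then $\kappa'=S'$, the pair $(C,T)$ is admissible, and $|C|\le N$. Each $j\in T$ is high in $\omega'$, so $\theta_j\le Nb$ and therefore $g(c,T)\le Nb$. Moving the quantiles of $c$ within their cells changes $g$ by at most $2\max_{j\in C}\osc_j(c_j)$. Thus $g(c,T)\le\alpha(\omega)+g(\tilde c,T)$ for every $\tilde c$ in the same cells as $c$. These assignments form a fraction $L^{-|C|}$ of all assignments on $C$. Since $g\ge0$, the average of $g(\tilde c,T)$ over them is at most $L^N\bar g(C,T)\le\beta(\omega')$.
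\end{itemize}

It remains to bound the expectations. For $\alpha$, use the bound $Nb$ on the first $\sqrt L$ cells of each item. The oscillations on the remaining cells sum to at most $V_j(Q_j/\sqrt L)$. By (\ref{eq:scale}),
$$\Ex[\alpha]\le\sum_j\left(\frac{Q_jNb}{\sqrt L}+\frac{2Q_j}{L}V_j\big(Q_j/\sqrt L\big)\right)\le\frac{(KN+2K)b}{\sqrt L}\le\eps^3b.$$
For admissible $(C_1,T_1)$, every item outside $C_1$ has $Q_j\le1/2$ and hence $1-Q_j\ge4^{-Q_j}$. It follows that $\Pr[S\supseteq C_1\cup T_1]\le4^K\Pr[S=C_1\cup T_1]$. So $\Ex[\beta]\le\Ex[D]+(1+4^KL^N)\Ex[G]$. As $(1+4^KL^N)Ke^{3K}\sqrt\rho$ is negligible, Lemmas~\ref{lem:drop} and~\ref{lem:plant} give $\Ex[\beta]\le2\eps^3b+\eps^3\theta\cdot y'$.
\end{proof}

\subsection{The Upper Bound}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
We first define a solution on states, and write $h(\omega)$ for the excess vector of $\omega$. Note that $U(\omega)=\Ex[u^*(v)\mid\omega]$. Let $\bar a(\omega)$ equal $\Ex[x^*(v)\mid\omega]$ on kept items and $0$ elsewhere. Put
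$$\bar u(\omega)=U(\omega)+\alpha(\omega),\qquad\bar p(\omega)=\big(h(\omega)+\Delta\big)\cdot\bar a(\omega)-U(\omega)+D(\omega)+\beta(\omega).$$
We claim that, for all states $\omega$ and $\omega'$,
\begin{equation}\label{eq:states}
\bar u(\omega)\ge h(\omega)\cdot\bar a(\omega')-\bar p(\omega').
\end{equation}

Take $c$ and $T$ as in Lemma~\ref{lem:split}. Build $w=v(c,T)$ and $v'=v(\omega',\emptyset)$ from the same random draws. They agree outside $S'$, and $w_j-v'_j\ge-D(\omega')$ on $S'\setminus\kappa'$. For $j\in\kappa'$ we have
$$v'_j=\theta_j+h_j(\omega')\qquad\text{and}\qquad w_j\ge\theta_j+h_j(\omega)-\Delta_j.$$
Indeed, if $j\in S$, then $w_j$ is the value of $j$ in $\omega$. If $j\notin S$, then $h_j(\omega)=0$ and (\ref{eq:order}) applies. Now use (\ref{eq:subgrad}) at $v'$ and take expectations:
$$U(c,T)\ge U(\omega')+\big(h(\omega)-h(\omega')-\Delta\big)\cdot\bar a(\omega')-D(\omega').$$
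On the other hand, $U(c,T)=U(c)+g(c,T)\le U(\omega)+\alpha(\omega)+\beta(\omega')$. These two inequalities give (\ref{eq:states}).

Let $a(s),p(s),u(s)$ be the conditional expectations of $\bar a,\bar p,\bar u$ given the signal $s$. Since $h$ depends only on the signal, averaging (\ref{eq:states}) over independent states with signals $s$ and $s'$ gives (\ref{lp:u}). Do this for every buyer. The rule $\Ex[x^*_i(v_i)\mid s_i]$ is feasible, has expectation $y'$, and dominates $a$. So (\ref{lp:F}) and (\ref{lp:a}) hold.

Finally we bound the objective, again for one buyer. Lemmas~\ref{lem:drop} and~\ref{lem:split} give
$$\Ex[r]=\Ex[\Delta\cdot\bar a+D+\alpha+\beta]\le\Delta\cdot y'+\eps^2(\theta\cdot y'+b).$$
Since $v_j-h_j\le\theta_j+D$ for all $j$,
$$\Ex[p]\ge\Ex[h\cdot x^*-u^*]=\Ex[p^*-(v-h)\cdot x^*]\ge\Ex[p^*]-\theta\cdot y'-\eps^3b.$$
The buyer therefore contributes at least $\Ex[p^*]-2\eps b$ to $\Phi$. Summing over the buyers proves the lemma.
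\end{proof}

\section{Rounding the relaxation}\label{sec:round}

A \emph{near-solution} of $\mathrm{LP}(y)$ satisfies (\ref{lp:a}) and (\ref{lp:u}), and has $a$ within $\delta$ of a feasible rule in every coordinate. This section shows that the relaxation is almost tight when $y'$ equals the guess.

\begin{lemma}\label{lem:round}
Given a near-solution of $\mathrm{LP}(y)$ with $y'=y$ and objective $\Phi$, we can compute in polynomial time a draft with score at least $(\Phi-6\eps B(y))/(1+9\eps)$.
\end{lemma}

\subsection{Construction of the Draft}

For a light pair let $\zeta_{ij}=y_{ij}-\Ex[a_{ij}(s_i)]\ge0$, and for other pairs let $\zeta_{ij}=0$. This is allocation for which the program has been credited, but which $a$ does not deliver. We deliver it on spare items, in proportion to the buyer's unused demand. Let
$$\ell_i(s)=1+\eps-\sum_ja_{ij}(s)\in[\eps,2],\qquad\bar\ell_i=\Ex[\ell_i(s_i)]\ge\eps+\sum_j\zeta_{ij}.$$
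Call $A_i$ \emph{typical} if $|A_i|\le(K')^2$ and $\sum_{j\in A_i}\zeta_{ij}/\pi_{ij}\le\bar\ell_i$. Define
$$w_{ij}=\begin{cases}\zeta_{ij}/(\pi_{ij}\bar\ell_i)&\text{if $A_i$ is typical and $j\in A_i$,}\\0&\text{otherwise,}\end{cases}
\qquad z_{ij}=\begin{cases}w_{ij}\,\ell_i(s_i)&\text{if $i$ is regular,}\\0&\text{otherwise.}\end{cases}$$
Since $\zeta_{ij}/\pi_{ij}\le4/K'$ for light pairs, setting $\gamma=4/(\eps K')$ gives
\begin{equation}\label{eq:w}
w_{ij}\le\gamma,\qquad\sum_jw_{ij}\le1,\qquad\bar\ell_i\,\Ex[w_{ij}]\le\zeta_{ij},\qquad z_{ij}\le2\gamma\le\delta.
\end{equation}

Conditioned on $j\in A_i$, the size of $A_i$ has mean at most $1+K'/4$. The sum $\sum_{k\in A_i}\zeta_{ik}/\pi_{ik}$ then has mean at most $\bar\ell_i-\eps+4/K'$ and variance at most $4/K'$. By the inequalities of Markov and Chebyshev, $A_i$ is atypical with negligible conditional probability. By Lemma~\ref{lem:drop}, irregular signals contribute at most $4K^{-9}\le\eps\bar\ell_i$ to $\bar\ell_i$. As $A_i$ and $s_i$ are independent,
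\begin{equation}\label{eq:z}
(1-2\eps)\zeta_{ij}\le\Ex[z_{ij}]\le\zeta_{ij}.
\end{equation}

The message $\sigma_i$ is $(s_i,A_i)$ if $A_i$ is typical, and $(s_i,\emptyset)$ otherwise. It determines $z_i$. There are polynomially many messages, and their probabilities can be computed exactly. Define
$$\tilde x_{ij}(\sigma_i)=\begin{cases}a_{ij}(s_i)+\delta&\text{if } j\in\kappa_i,\\z_{ij}&\text{otherwise,}\end{cases}
\qquad\tilde P_i(\sigma_i)=p_i(s_i)+\theta_i\cdot\tilde x_i(\sigma_i).$$
The extra $\delta$ on kept items offsets anything a buyer could gain by presenting a valuable item as a spare one. The draft is $(\tilde x,\tilde P)$ divided by $1+9\eps$. The main work is to prove that it is feasible.

\begin{lemma}\label{lem:feasible}
The rule $\tilde x/(1+9\eps)$ is feasible.
\end{lemma}

The proof occupies the next two subsections. It need not be efficient, because Lemma~\ref{lem:exact} finds its own allocation procedure.

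\subsection{Making the Allocation Local}

Regard buyers and items as vertices, and high pairs as edges. The resulting \emph{high graph} has independent edges and expected degrees at most $K$. The \emph{exploration of depth $t$} from a vertex $k$ reveals the states of all pairs incident to vertices at distance less than $t$ from $k$. In particular, the exploration of depth $1$ from buyer $i$ reveals $\omega_i$. The \emph{load} of a matrix at a vertex is the corresponding row or column sum. In this section $\omega$ denotes the states of all pairs. Let $J=1/\delta^2$ and $d=J+2$.

\begin{lemma}\label{lem:local}
There is a fractional matching $X=X(\omega)$ such that
$$a_{ij}(s_i)-2\delta\le\Ex[X_{ij}\mid\omega_i]\le a_{ij}(s_i)\quad\text{for all $i,j$},$$
and such that its load at each vertex is determined by the exploration of depth $d$ from that vertex.
\end{lemma}
\begin{proof}
Since $\calF$ is closed under decreasing coordinates, there is a feasible $a^\circ$ with $a-\delta\le a^\circ\le a$. Let $M(\omega)\in\calP$ be the expected matching chosen by a procedure for $a^\circ$. Then $\Ex[M_{ij}\mid\omega_i]=a^\circ_{ij}(s_i)$, and $M_e=0$ unless $e$ is high. For an endpoint $k$ of $e$, let $Y^t_{e,k}$ be the conditional expectation of $M_e$ given the exploration of depth $t$ from $k$. For $e=(i,j)$ set
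$$X_e=\frac1J\sum_{t=1}^J\min\big\{Y^t_{e,i},\ Y^{t+1}_{e,j}\big\}.$$
Since $\sum_{e\ni k}Y^t_{e,k}\le1$ for all $k$ and $t$, we have $X\in\calP$. The matrix $X$ vanishes off the high graph, so the load at $k$ depends only on explorations of depth at most $J+1$ from $k$ and its neighbors. These are determined by the exploration of depth $d$ from $k$.

Condition on a state $\omega_i$ in which $e$ is high; otherwise the inequalities are trivial. The exploration of depth $t+1$ from either endpoint of $e$ then determines the exploration of depth $t$ from the other. Hence
$$Y^1_{e,i},\,Y^2_{e,j},\,Y^3_{e,i},\ldots\qquad\text{and}\qquad Y^2_{e,i},\,Y^3_{e,j},\,Y^4_{e,i},\ldots$$
are martingales with values in $[0,1]$ and mean $a^\circ_{ij}(s_i)$. In each of them the expected squared increments sum to at most $1/4$. The differences $Y^{t+1}_{e,j}-Y^t_{e,i}$ are distinct increments of these two martingales. By the Cauchy--Schwarz inequality, the average over $t\le J$ of their expected absolute values is at most $1/\sqrt{2J}\le\delta$. So $\Ex[X_e\mid\omega_i]$ lies between $a^\circ_{ij}(s_i)-\delta$ and $a^\circ_{ij}(s_i)$.
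\end{proof}

We give every vertex capacity $1+\eps$, and define the \emph{slack} of an item $j$ and of a buyer $i$ by
$$\phi_j=1+\eps-\sum_iX_{ij},\qquad\phi_i=\Big(1+\eps-\sum_jX_{ij}\Big)\cdot\frac{\ell_i(s_i)}{\Ex[\,1+\eps-\sum_jX_{ij}\mid\omega_i\,]}.$$
By Lemma~\ref{lem:local}, the last fraction is at most $1$, and each slack $\phi_k\in[0,2]$ is determined by the exploration of depth $d$ from $k$. Writing $\bar\phi_k=\Ex[\phi_k]$, we have
\begin{equation}\label{eq:slack}
\Ex[\phi_i\mid\omega_i]=\ell_i(s_i),\qquad\bar\phi_i=\bar\ell_i,\qquad\bar\phi_j\ge\eps+\sum_i\zeta_{ij}.
\end{equation}

Let $\tilde\omega$ be an independent copy of $\omega$. Call two vertices \emph{close} if they are within distance $2d$ in the union of the two high graphs. Let $\Lambda=N(2K)^{2d}$, which is $2^{K^{O(1)}}$. Counting simple paths shows that the expected number of vertices close to a given vertex is at most $\Lambda$. For a buyer $i$, the same bound holds conditioned on any regular $\omega_i$: the expected number of simple paths of length $t\ge1$ from $i$ is then at most $(N+K)(2K)^{t-1}$.

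\begin{lemma}\label{lem:corr}
Let $\omega_i$ be a regular state of buyer $i$. For every item $j$,
\begin{equation}\label{eq:corr1}
\big|\Ex[\phi_i(\phi_j-\bar\phi_j)\mid\omega_i]\big|\le4\Pr[\text{$i$ and $j$ are close}\mid\omega_i].
\end{equation}
For any fixed weights $c_k\in[0,\eta]$ on the vertices,
\begin{equation}\label{eq:corr2}
\Ex\Big[\,\big|\textstyle\sum_kc_k(\phi_k-\bar\phi_k)\big|\ \Big|\ \omega_i\Big]\le2\eta\Lambda+2\sqrt{\eta\Lambda\textstyle\sum_kc_k}.
\end{equation}
\end{lemma}
\begin{proof}
For a vertex $k$, form $\omega^{(k)}$ from $\omega$ by replacing each state revealed in the exploration of depth $d$ from $k$ by its state in $\tilde\omega$. Given the outcome of the exploration, the unrevealed states have their original product distribution. So $\omega^{(k)}$ is distributed as $\omega$ and is independent of that outcome.

A pair on which $\omega$ and $\omega^{(k)}$ differ is an edge of the union graph, and both its endpoints are within distance $d$ of $k$ in that graph. If $k'$ is not close to $k$, the exploration of depth $d$ from $k'$ meets no such pair, so $\phi_{k'}(\omega)=\phi_{k'}(\omega^{(k)})$. Therefore
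$$|\mathrm{Cov}(\phi_k,\phi_{k'})|=\big|\Ex\big[\phi_k(\omega)\big(\phi_{k'}(\omega)-\phi_{k'}(\omega^{(k)})\big)\big]\big|\le4\Pr[\text{$k$ and $k'$ are close}].$$
The same computation with $k=i$, conditioned on $\omega_i$, gives (\ref{eq:corr1}).

Summing the covariances shows that $\sum_kc_k\phi_k$ has variance at most $4\eta\Lambda\sum_kc_k$. Given $\omega_i$, replacing $\omega$ by $\omega^{(i)}$ changes this sum by at most $2\eta\Lambda$ in expected absolute value. After the replacement it has its unconditional distribution. This gives (\ref{eq:corr2}).
\end{proof}

\subsection{Allocating the Spare Items}

\begin{proof}[Proof of Lemma~\ref{lem:feasible}]
Define
$$F_i=\sum_j\frac{w_{ij}\phi_j}{\bar\phi_j},\qquad H_j=\sum_i\frac{w_{ij}\phi_i}{\bar\phi_j},\qquad
Z_{ij}=\frac{w_{ij}\,\phi_i\,\phi_j}{\bar\phi_j\max(1,F_i)\max(1,H_j)}.$$
Then $\sum_jZ_{ij}\le\phi_i$ and $\sum_iZ_{ij}\le\phi_j$, so $(X+Z)/(1+\eps)\in\calP$.

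Fix a buyer $i$, and condition on $A_i$ and on a regular $\omega_i$. We claim that there is a negligible $\nu$ such that, for every $j$,
\begin{equation}\label{eq:overflow}
\Ex\big[(F_i-1)^++(H_j-1)^+\ \big|\ \omega_i,A_i\big]\le\nu.
\end{equation}
Recall that $w$ depends only on the spare sets, which are independent of $\omega$.

For $F_i$, use (\ref{eq:corr2}) with the weights $c_j=w_{ij}/\bar\phi_j\le\gamma/\eps$ on the items. They satisfy $\sum_jc_j\le1/\eps$ and $\sum_jc_j\bar\phi_j\le1$, so $(F_i-1)^+$ has negligible expectation.

For $H_j$, first condition on all spare sets, and use (\ref{eq:corr2}) with the weights $c_k=w_{kj}/\bar\phi_j\le\gamma/\eps$ on the buyers. By (\ref{eq:w}) and (\ref{eq:slack}), $\Ex[\sum_kc_k\mid A_i]\le2/\eps$. By Jensen's inequality, $|H_j-\sum_kc_k\bar\phi_k|$ has negligible expectation. The terms $c_k\bar\phi_k$ are independent and lie in $[0,2\gamma/\eps]$. By (\ref{eq:w}) and (\ref{eq:slack}) again, the sum of those with $k\ne i$ has mean at most $1$, and hence variance at most $2\gamma/\eps$. So $(\sum_kc_k\bar\phi_k-1)^+$ also has negligible expectation. This proves (\ref{eq:overflow}).

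We have $1/(\max(1,F_i)\max(1,H_j))\ge1-(F_i-1)^+-(H_j-1)^+$. Together with (\ref{eq:slack}), (\ref{eq:corr1}) and (\ref{eq:overflow}), this gives
$$\Ex[Z_{ij}\mid\omega_i,A_i]\ge z_{ij}-\tau_{ij},\qquad\text{where}\quad\tau_{ij}=\frac4\eps\Big(\gamma\Pr[\text{$i$ and $j$ are close}\mid\omega_i]+\nu w_{ij}\Big).$$
For an irregular buyer the same inequality holds with $\tau_{ij}=0$, because $z_{ij}=0$. Every row sum of $\tau$, and the expectation of every column sum, is at most $(4/\eps)(\gamma\Lambda+\nu/\eps)$, which is negligible. By Lemma~\ref{lem:local},
$$\tilde x_{ij}(\sigma_i)\le\Ex[X_{ij}+Z_{ij}\mid\sigma_i]+\Big(3\delta\cdot\one[j\in\kappa_i]+\Ex[\tau_{ij}\mid\sigma_i]\Big).$$
The first term is $1+\eps$ times a feasible rule. The second has row sums and expected column sums at most $3\delta N+\eps=4\eps$, since a buyer keeps at most $N$ items and an item is high for at most $K$ buyers in expectation. By Lemma~\ref{lem:half}, it is $8\eps$ times a feasible rule. The lemma follows, since $\calF$ is convex and closed under decreasing coordinates.
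\end{proof}

\subsection{Analysis of the Score}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Scaling the allocations and prices scales the score, so it suffices to bound the score of $(\tilde x,\tilde P)$. Fix a buyer with values $v$, signal $s$ and message $\sigma$, omit her index, and write $h=h(s)$.

On kept items $v_j-\theta_j=h_j$, and on spare items $v_j-\theta_j\ge-\Delta_j$ by (\ref{eq:order}). Her utility from her own message is thus
$$(v-\theta)\cdot\tilde x(\sigma)-p(s)\ \ge\ h\cdot a(s)-p(s)+\delta\|h\|_1-\Delta\cdot z.$$
Let $\sigma'$ be any message, with signal $s'$. For every $j$ we have $v_j-\theta_j\le h_j+D$, and $\tilde x_j(\sigma')\le a_j(s')+\delta$ by (\ref{eq:w}). Also $\|\tilde x(\sigma')\|_1\le2$ by Lemma~\ref{lem:feasible}. By (\ref{lp:u}), her utility from $\sigma'$ is at most
$$h\cdot a(s')-p(s')+\delta\|h\|_1+2D\ \le\ u(s)+\delta\|h\|_1+2D.$$
The right side is nonnegative, so $\reg\le r(s)+2D+\Delta\cdot z$. The terms $\delta\|h\|_1$ have cancelled, which is why no bound on the high values is needed. By Lemma~\ref{lem:drop} and (\ref{eq:z}),
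$$\sum_i\Ex[\reg_i]\le\sum_i\Ex[r_i(s_i)]+2\eps^3B(y)+\Delta\cdot y.$$

Since $\tilde x\ge a+z$, (\ref{eq:z}) gives $\Ex[\tilde x_e]\ge(1-2\eps)y_e$ for light pairs. All other pairs have $\theta_e=\Delta_e$. Hence
$$\sum_i\Ex[\tilde P_i(\sigma_i)]\ge\sum_i\Ex[p_i(s_i)]+(1-2\eps)\,\theta\cdot y-\Delta\cdot y.$$
By the definition of $\Phi$ and (\ref{eq:gap}), the score of $(\tilde x,\tilde P)$ is at least
$$\Phi-3\eps\,\theta\cdot y-(1+2/\eps)\,\Delta\cdot y-2\eps^2B(y)\ \ge\ \Phi-6\eps B(y).\qedhere$$
\end{proof}

\section{A polynomial-time approximation scheme}\label{sec:alg}

It remains to find a good guess. We use two standard forms of the ellipsoid method~\cite[Chapters 3 and 6]{GLS88}. In both, the method queries rational points of polynomial length, and receives linear inequalities that are violated at those points.
\begin{enumerate}
\item[(E1)] If the inequalities have a polynomial length bound fixed in advance, and every query receives one, then the method stops after polynomially many queries, and the inequalities received have no common solution.
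\item[(E2)] If all the inequalities hold on a fixed cube of inverse polynomial side inside the unit cube, then at most a known polynomial number of queries can receive one.
\end{enumerate}

\begin{lemma}\label{lem:cut}
Given a guess $y$ and a rational number $\Gamma$, we can find one of the following in randomized polynomial time:
\begin{enumerate}
\item a draft with score at least $(\Gamma-48\eps\,\emph{\opt})/(1+9\eps)$;
\item a linear inequality that fails at $y$, but holds at the ex-ante allocation of every BIC and IR auction with revenue at least $\Gamma+16\eps\,\emph{\opt}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi$ be the explicit system consisting of $\Phi\ge\Gamma$ and all constraints of $\mathrm{LP}(y)$ other than (\ref{lp:F}). Fix $y'=y$ and run (E1) on the remaining variables. If a query violates $\Pi$, return a violated constraint. Otherwise apply Lemma~\ref{lem:oracle} to $a$ with $\xi=\delta$. If it returns an inequality, pass it on. If it returns a procedure, the query is a near-solution with $\Phi\ge\Gamma$, and Lemmas~\ref{lem:round} and~\ref{lem:bench} give the first outcome.

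Suppose that a procedure is never returned. Add to $\Pi$ the polynomially many inequalities that were generated, and let $y'$ be a variable again. The resulting system has no solution with $y'=y$. By Farkas' lemma, linear programming finds a consequence of the system that involves only $y'$ and fails at $y$. The added inequalities hold on $\calF$. So by Lemmas~\ref{lem:upper} and~\ref{lem:bench}, the ex-ante allocation of every BIC and IR auction with revenue at least $\Gamma+16\eps\opt$ extends to a solution of the system, and satisfies this consequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $y^*$ be the ex-ante allocation of an optimal auction, and consider the cube
$$\mathcal Y=(1-\eps)y^*+\Big[\frac{\eps}{2nm},\frac{\eps}{nm}\Big]^{n\times m}.$$
Each of its points is the ex-ante allocation of a BIC and IR auction with revenue $(1-\eps)\opt$. This auction runs the optimal one with probability $1-\eps$, and otherwise allocates at most one randomly chosen pair for free.

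For each multiple $\Gamma$ of $\eps R^*$ in $[0,|I|R^*]$, run (E2) on the guess $y$. If a query violates $y\in\calP$ or a constraint $y_e\ge\eps/(2nm)$, return the violated constraint. Otherwise apply Lemma~\ref{lem:cut}. Stop when a draft is found, or when the number of queries exceeds the bound in (E2) for side $\eps/(2nm)$.

If $\Gamma\le(1-17\eps)\opt$, every inequality returned holds on $\mathcal Y$, so a draft must be found. The largest $\Gamma$ for which a draft is found is therefore at least $(1-18\eps)\opt$. Its draft has score at least
$$\frac{1-66\eps}{1+9\eps}\,\opt\ge(1-75\eps)\opt.$$
Lemma~\ref{lem:exact} turns this draft into a BIC and ex-post IR auction whose revenue is at least $(1-\eps)^2(1-76\eps)\opt\ge(1-80\eps)\opt$. For every guess, $K$ and $K'$ are at most $K_{1/\eps^2}$, which depends only on $\eps$. So all steps take polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:menu}]
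Take the same auction, without the final change of payments in the proof of Lemma~\ref{lem:exact}. It uses only each buyer's choice from her random menu. The menu has one entry for each message, and $\tilde x_i(\sigma)$ has at most $N+(K')^2$ nonzero coordinates.
\end{proof}

\section{Conclusions}\label{sec:conc}

With independent values, the optimal revenue from any number of unit-demand buyers can be approached within any fixed accuracy in polynomial time, although exact optimization is intractable for a single buyer.

The most immediate question is the dependence on $\eps$. The tower arises because Lemmas~\ref{lem:split} and~\ref{lem:feasible} need $K'$ to be exponentially larger than $K$. Is there a scheme with running time $c(\eps)\cdot\mathrm{poly}(|I|)$? Our auction is Bayesian incentive compatible, and the proof does not address the optimal dominant-strategy auction. It would also be interesting to treat buyers who may want any given number of items, and feasibility constraints other than matchings.

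\end{document}
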